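\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathcal D}
\newcommand{\JJ}{\mathcal J}
\newcommand{\TT}{\mathcal T}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}

\begin{document}
\title{Stability of phase coexistence\\ in gradient fields and spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider spin systems and gradient fields on $\Z^d$, $d\ge3$, with a general isotropic nearest-neighbor potential at any temperature. We prove that a first-order transition survives every small perturbation within this class, unless each value inside the jump is the density of an ergodic Gibbs measure. When the coexisting phases have affinely independent densities, all nearby phase diagrams have the form prescribed by the Gibbs phase rule. No Peierls condition, mixing property or correlation inequality is assumed, and the phases may be massless. There are two applications to gradient fields. The order-disorder transition of Biskup and Koteck\'y terminates either at a critical point, where the coexisting densities merge, or in a continuum of ergodic phases. The double-well model breaks translation symmetry at low temperatures in high dimensions.
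\end{abstract}

\section{Introduction}
\subsection{Phase diagrams}
A first-order transition is expected to be robust. If two phases coexist and the interaction is changed slightly, a small adjustment of one field should restore the coexistence. More generally, $k+1$ phases should coexist on a manifold of codimension $k$, from which manifolds with fewer phases emanate. A line of first-order transitions may then branch, or its two phases may merge at a critical point, but it should not simply stop. This picture, the strong form of the \emph{Gibbs phase rule}, was put forward as a mathematical problem by Ruelle~\cite{Ruelle}.

The picture does not follow from general thermodynamics, because a convex function with a corner is a limit of smooth convex functions. It is in fact false in large spaces of long-range interactions \cite{DvE,Israel}. For a concrete example, take the one-dimensional Ising model with couplings $|x-y|^{-2}$. At its transition temperature it has exactly two ergodic phases, and at every higher temperature the transition in the magnetic field is absent \cite{ACCN,Raoufi}.

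For short-range interactions the phase rule is a conclusion of Pirogov--Sinai theory \cite{PS,DZ}. That theory needs a small parameter and uses convergent expansions in each phase. Chessboard estimates \cite{FILS,KS} and comparison with mean-field theory \cite{BC} dispense with the expansions, but they too need a small parameter. In this paper we show that, for isotropic nearest-neighbor models in $d\ge3$, the phase rule needs none.

\subsection{Gradient models of interest}
Our motivation comes from gradient fields. These are real heights $(\phi_x)$ with energy $\sum_bV(\eta_b)$, where $\eta_b=\phi_y-\phi_x$ for the edge $b=\langle x,y\rangle$. Their phases are massless. For uniformly convex $V$ there is one ergodic Gibbs measure for each tilt \cite{FS}. Biskup and Koteck\'y \cite{BK} showed that this fails for
\begin{equation}\label{BK}
\e^{-V(\eta)}=\e^{h}\,\e^{-q\eta^2/2}+\e^{-\eta^2/2}.
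\end{equation}
The two terms describe ordered and disordered edges. For $d=2$ and large $q$, the density of ordered edges jumps at one value of $h$. The model and its relatives have since been studied in depth; see \cite{Buchholz} for uniqueness and \cite{BS,BCS} for scaling limits.

Two questions raised in \cite{BK} lie beyond the method used there. First, it is suggested in \cite[Sect.~2.3]{BK} that, as $q$ decreases, the jump gives way to critical behavior at some $q>1$. To prove this one must exclude an abrupt end of the transition line, in a regime with no small parameter.

The second question, from \cite[Sect.~1.2]{BK}, concerns the double-well potential
\begin{equation}\label{DW}
V(\eta)=\beta(\eta^2-1)^2.
\end{equation}
Its ground states are the height functions with increments $\pm1$, and they have positive entropy. It was left open how much of their behavior survives at positive temperature, and symmetry breaking in a gradient model was expected to be hard to realize.

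Both are questions about the stability of phase coexistence. We address the first for $d\ge3$ and the second in high dimensions.

\section{Main results}
\subsection{Models and Gibbs measures}
Throughout, $d\ge3$. A configuration assigns a variable $\phi_x$ to each site of $\Z^d$ and a mark $\kappa_b$ to each edge. The marks range over a finite set, possibly a single point, with counting measure. The Hamiltonian is $\sum_bV_b$, where $V_b=V(\phi_x,\phi_y,\kappa_b)$ for $b=\langle x,y\rangle$. The \emph{potential} $V$ is real, continuous and symmetric in its first two arguments. It includes the inverse temperature. We treat two settings together.
\begin{itemize}
\item \emph{Spin systems.} Here $\phi_x$ ranges over a compact metric space with an a priori probability measure.
\item \emph{Gradient fields.} Here $\phi_x\in\R$ with Lebesgue measure, and $\phi$ is taken modulo additive constants. The potential depends only on $|\eta_b|$ and $\kappa_b$, and $V_b\ge c|\eta_b|-C$ for some $c>0$ and $C<\infty$.
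\end{itemize}
We say that $V'$ is \emph{$\delta$-close} to $V$ if $|V'-V|\le\delta(1+|V|)$. Convergence of potentials refers to this notion. For spin systems it is uniform convergence.

Gibbs measures are defined by the DLR equations \cite{Georgii,Sheffield}. A \emph{phase} is a shift-ergodic Gibbs measure. For gradient fields we also require zero tilt, that is, $\eta_b$ is integrable with mean zero.

For a full-rank lattice $\Lambda\subset2^j\Z^d$, let $\T=\Z^d/\Lambda$ be the corresponding torus and $\B$ its set of edges. Let $Z_\Lambda(V)$ be the partition function on $\T$; in the gradient case one height is pinned at zero. The \emph{pressure} is
\begin{equation}\label{pressure}
P(V)=\lim_{j\to\infty}\ \sup_{\Lambda\subset2^j\Z^d}\frac1{|\B|}\log Z_\Lambda(V).
\end{equation}
For spin systems this is the usual pressure per edge. For gradient fields, taking an upper limit spares us a discussion of convergence. It is finite: for an upper bound integrate along a spanning tree, and for a lower bound restrict to $|\phi_x|\le1$. The pressure is convex and monotone in $V$. Since $t\mapsto P(tV)$ is finite and convex on $(0,\infty)$, it follows that $P$ is continuous.

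Fix a bounded continuous edge observable $f$, with values in $\R^r$ and with the symmetries required of a potential. The \emph{density} of a shift-invariant measure $\mu$ is $\frac1d\sum_{i=1}^d\mu(f_{\langle0,e_i\rangle})$. Set
\begin{equation}
p_V(h)=P(V-h\cdot f),\qquad h\in\R^r.
\end{equation}
A \emph{first-order transition} occurs at $h$ when the subdifferential $\partial p_V(h)$ has more than one point. Finally, let
\begin{equation}
\DD(V)=\bigl\{v\in\partial p_V(0)\colon v\text{ is the density of a phase of }V\bigr\}.
\end{equation}
For spin systems the variational principle shows that $\DD(V)$ is simply the set of densities of all phases.

\subsection{Stability of phase coexistence}
Our first result says that a transition can be rounded off only when pure phases fill the entire jump.

\begin{theorem}\label{T:stable}
Suppose that $\DD(V)\ne\partial p_V(0)$. Then there is $c>0$ such that every potential $V'$ sufficiently close to $V$ admits a field $h(V')$ with
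\begin{equation}
\operatorname{diam}\partial p_{V'}\bigl(h(V')\bigr)\ge c .
\end{equation}
Moreover, $h(V')\to0$ as $V'\to V$.
\end{theorem}

The hypothesis holds whenever $V$ has a first-order transition at $h=0$ and at most countably many phases. If the fields distinguish the phases, we obtain the whole local phase diagram.

\begin{theorem}[Gibbs phase rule]\label{T:rule}
Suppose that $\DD(V)$ consists of affinely independent points $v_0,\dots,v_k$. Let $\epsilon>0$ be sufficiently small and let $B_i$ be the closed ball of radius $\epsilon$ about $v_i$. There is $\delta>0$ such that, for every $V'$ sufficiently close to $V$, there are convex functions $p_0,\dots,p_k$ on $\R^r$ with the following properties.
\begin{enumerate}
\item All subgradients of $p_i$ lie in $B_i$, and $p_{V'}(h)=\max_ip_i(h)$ for $|h|\le\delta$.
\item For $|h|\le\delta$, the set $\DD(V'-h\cdot f)$ meets $B_i$ if and only if $p_i(h)=p_{V'}(h)$.
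\item The differences $p_i-p_0$, $i=1,\dots,k$, are the first $k$ coordinates of a bi-Lipschitz homeomorphism $\Psi$ of $\R^r$, and $\Psi^{-1}(0)\to0$ as $V'\to V$.
\end{enumerate}
\end{theorem}

Say that phase $i$ is present at $h$ when the conditions in (2) hold. Then, for each choice of $m+1$ indices, the set of $h$ with $|h|<\delta$ at which exactly those phases are present is a non-empty Lipschitz manifold of codimension $m$. The functions $p_i$ play the role of the metastable free energies of Pirogov--Sinai theory.

Both theorems rest on the following fact.

\begin{theorem}\label{T:limit}
Let $V_n\to V$. Suppose that each $p_{V_n}$ is differentiable at $0$ and that $\nabla p_{V_n}(0)\to v$. Then $v\in\DD(V)$.
\end{theorem}

In particular, every extreme point of $\partial p_V(0)$ is the density of a phase. So the transitions in Theorem~\ref{T:stable} come with coexisting phases whose densities differ by at least $c$.

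\subsection{Consequences for gradient fields}
To represent \eqref{BK}, mark each edge as ordered or disordered, with energy $q\eta_b^2/2$ or $\eta_b^2/2$ respectively. Let $f_b$ be the indicator that $b$ is ordered. Write $p_q(h)$ for the pressure, $q\ge1$, and let
\[
\Delta(q)=\sup_h\operatorname{diam}\partial p_q(h)
\]
be the largest jump in the density of ordered edges.

\begin{theorem}\label{T:critical}
Let $d\ge3$. Then $\Delta(q)>0$ for all large $q$, and $q_\star=\inf\{q\colon\Delta(q)>0\}$ is strictly larger than one. Exactly one of the following holds, for some $h_\star\in\R$.
\begin{enumerate}
\item[(a)] $\Delta(q)\to0=\Delta(q_\star)$ as $q\to q_\star$. There are points $(q_n,h_n)\to(q_\star,h_\star)$ at which two zero-tilt phases with different densities coexist, and the two densities have a common limit.
\item[(b)] $\partial p_{q_\star}(h_\star)$ is a non-degenerate interval, and each of its points is the density of a zero-tilt phase at $(q_\star,h_\star)$.
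\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:well}
There is $d_0$ such that, for $d\ge d_0$ and $\beta\ge\beta_0(d)$, the potential \eqref{DW} has a gradient Gibbs measure that is invariant under the even translations of $\Z^d$ and singular with respect to its unit shifts. It has zero tilt, in the sense that spatial averages of $\nabla\phi$ vanish almost surely.
\end{theorem}

Theorems \ref{T:stable}--\ref{T:limit} are proved in Sect.~\ref{S:proofs}, Theorem~\ref{T:critical} in Sect.~\ref{S:critical} and Theorem~\ref{T:well} in Sect.~\ref{S:well}.

\subsection{Discussion}
The case excluded in Theorem~\ref{T:stable} does occur. For the plane rotator at low temperature, with $f$ the first spin component averaged over an edge, rotations of one phase produce every density inside the jump. Alternative (b) of Theorem~\ref{T:critical} describes the same situation. The model \eqref{BK} has no visible symmetry that could cause it, so we expect (a), but we have not excluded (b). Nor do we obtain critical exponents.

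Theorem~\ref{T:rule} assumes nothing about the individual phases. One of them may be critical and may split under the perturbation. This is why phases are identified only up to the balls $B_i$.

The proofs use an infrared bound, a tool introduced by Fr\"ohlich, Simon and Spencer \cite{FSS}. The uniformity of that bound in the parameters is the key to the forbidden-gap arguments of Biskup and Chayes \cite{BC}. It is also used by Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} to exclude long-range order in the critical free Ising state, and Theorem~\ref{T:limit} extends that step to general models. The classical bound requires a coupling of ferromagnetic form and controls only the spin in that coupling. It does not cover energy-like observables such as the density of ordered edges.

We use instead the spectral representation associated with diagonal reflections. The idea of comparing different momenta in this way comes from the sliding-scale infrared bound of Aizenman and Duminil-Copin \cite[Sect.~5]{ADC}. For their ferromagnets, correlation inequalities supply a single state that is reflection positive in all directions. Here a substitute has to be constructed.

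\subsection{Outline of the proof}
In Sect.~\ref{S:spectral} we show that a bounded two-point function which is reflection positive in all diagonal directions obeys an infrared bound, with a constant depending only on $d$. In such a state, the average of $f$ over a box of side $\ell$ is within $C\ell^{1-d/2}$ of its infinite-volume limit. Since the rate is universal, a sequence of such states with non-random densities cannot converge to a mixture of different densities. This gives Theorem~\ref{T:limit}, and convex analysis gives the other two general theorems.

The difficulty is to find such a state. The cubic torus does not provide one directly: the map $(x_1,x_2)\mapsto(x_2,x_1)$ fixes the plane $x_1=x_2$ pointwise, but it shifts the opposite plane within itself. Each diagonal direction needs its own torus, and different tori could select different states.

We therefore add a weak pair interaction $\epsilon|u|^{-d-2}$. For each direction, it can be perturbed by a dense set of symmetric pair interactions without losing reflection positivity in that direction. Comparing subgradients of the pressure then transfers the positivity from all the tori to one state. Finally we let $\epsilon\downarrow0$.

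\subsection{Limitations}
The perturbed potential $V'$ must again be an isotropic nearest-neighbor potential, and gradient fields are treated at zero tilt only. The argument also fails in $d=2$, the dimension considered in \cite{BK}, because $|k|^{-2}$ is not integrable there. We do not settle any of these further cases.

\section{Spectral calculations}\label{S:spectral}
This section contains the harmonic analysis; it does not involve the potential. Let $\LL\subset\frac12\Z^d$ be the set of sites and edge midpoints of $\Z^d$, and let
\[
\Phi=\{\pm e_i\pm e_j\colon i\ne j\}.
\]
For $n\in\Phi\cup\{e_1,\dots,e_d\}$ and $m\in\Z$, let $\theta_{n,m}$ be the reflection in the plane $z\cdot n=m$. It preserves $\Z^d$ and $\LL$. No edge has endpoints strictly on opposite sides of this plane, and an edge whose midpoint is in the plane lies in it entirely. We abbreviate $\theta_n=\theta_{n,0}$.

\subsection{One diagonal direction}
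A \emph{kernel} is a symmetric positive semidefinite function $c\colon\LL\times\LL\to[-1,1]$ that is invariant under shifts by $\Z^d$. Its \emph{averaged correlation} is
\begin{equation}\label{G}
G(u)=\sum_{z\in\LL/\Z^d\colon z+u\in\LL}c(z,z+u),\qquad u\in\tfrac12\Z^d.
\end{equation}
For each $z$, the function $x\mapsto c(z,z+x)$ on $\Z^d$ is the Fourier transform of a positive measure $S_z$ on $(\R/2\pi\Z)^d$. The \emph{spectral measure} $S=\sum_{z\in\LL/\Z^d}S_z$ is determined by $G$ and has mass at most $d+1$.

For $n\in\Phi$, we call a kernel \emph{$n$-positive} if, for every $m$, it is invariant under $\theta_{n,m}$ and $c(\theta_{n,m}z,z')$ is positive semidefinite on $\{z\colon z\cdot n\ge m\}$. Put $w_n(k)=|1-\e^{\ii k\cdot n}|^2$. Let $A_n$ be the operator that averages a function or a measure over the shifts $k\mapsto k+sn$, $s\in[0,2\pi]$.

\begin{lemma}\label{L:one}
The spectral measure of an $n$-positive kernel satisfies
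\begin{equation}\label{Harnack}
w_nS\le12\,A_n(w_nS).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat each $S_z$, and we may choose the representative $z$ so that $z\cdot n\in\{0,\frac12\}$. Realize $c$ as the Gram matrix of vectors $(X_{z'})_{z'\in\LL}$ spanning a complex Hilbert space. The reflection $\theta=\theta_n$ and the shift $\tau$ by $n$ act unitarily, and $\theta\tau=\tau^{-1}\theta=\theta_{n,-1}$.

On the span of $\{X_{z'}\colon z'\cdot n\ge0\}$, the form $(Y,Y')=\langle\theta Y,Y'\rangle$ is positive semidefinite. For this form $\tau$ is symmetric. It is also non-negative, by positivity for $\theta_{n,-1}$. Since $(Y,\tau^mY)$ is bounded in $m\ge0$, repeated use of the Cauchy--Schwarz inequality shows that $\tau$ induces a self-adjoint operator $T$ with $0\le T\le1$.

Let $a$ be a finitely supported function on $\Z^d\cap n^\perp$, and set
\[
F=\sum_ya(y)X_{z+y},\qquad F'=\tau\theta F,\qquad D=(\tau-1)F.
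\]
Both $F$ and $F'$ belong to the span above. As $\theta(\tau-1)F'=-\tau^{-2}D$, we have for $m\ge0$
\[
\langle D,\tau^{m+2}D\rangle=-\bigl((1-T)F',T^m(1-T)F\bigr).
\]
The Cauchy--Schwarz inequality and a geometric series now give
\[
2\sum_{m\ge2}|\langle D,\tau^mD\rangle|\le\bigl(F,(1-T)F\bigr)+\bigl(F',(1-T)F'\bigr).
\]
The two terms on the right are real, and they equal $-\langle\theta F,D\rangle$ and $\langle\theta F,\tau^{-3}D\rangle$. Their sum is $\langle(\tau^3-1)\theta F,D\rangle$. This is at most $3\|D\|^2$, because $\|(\tau-1)\theta F\|=\|D\|$. Hence
\[
\sum_{m\in\Z}|\langle D,\tau^mD\rangle|\le6\|D\|^2 .
\]
So the spectral measure of $D$ under $\tau$ has density at most $6\|D\|^2$ with respect to normalized Lebesgue measure on the circle. In other words,
\begin{equation}\label{test}
\int\psi\,w_n\,\dd S_z\le6\int(A_n\psi)\,w_n\,\dd S_z
\end{equation}
whenever $\psi(k)=|\hat a(k)|^2g(k\cdot n)$ with $g\ge0$ continuous and $2\pi$-periodic.

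The map $k\mapsto(k\bmod\R n,\ k\cdot n)$ is a homomorphism onto a product of two tori, with kernel $\{0,\pi n\}$. The functions $|\hat a|^2$ are uniformly dense among non-negative continuous functions on the first factor. By partitions of unity, \eqref{test} therefore holds for all continuous $\psi\ge0$ that are invariant under the shift by $\pi n$. For a general $\psi\ge0$, apply it to $\psi+\psi(\cdot+\pi n)$.
\end{proof}

\subsection{All diagonal directions}
Let $w=\sum_{n\in\Phi}w_n$ and $\boldsymbol\pi=(\pi,\dots,\pi)$. The function $w$ vanishes only at $0$ and $\boldsymbol\pi$, and it is bounded below by a multiple of the squared distance to these two points.

\begin{lemma}\label{L:all}
Let $S$ be a measure of mass at most $d+1$ that obeys \eqref{Harnack} for every $n\in\Phi$. Then, with $C_d$ depending only on $d$,
\begin{equation}\label{IR}
w(k)\,S(\dd k)\le C_d\,\dd k .
\end{equation}
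\end{lemma}

\begin{proof}
We claim that, if $W$ is a proper subspace of $\R^d$, then each $n\in\Phi\cap W$ is a sum of two elements of $\Phi\setminus W$. Let $U\ne\{0\}$ be the span of $\Phi\setminus W$. If $n$ is not orthogonal to $U$, then $n\cdot n'=1$ for some $n'\in\Phi\setminus W$. In that case $n''=n-n'\in\Phi\setminus W$, so the claim holds for $n$ and also $n\in U$. Thus every element of $\Phi$ lies in $U$ or in $U^\perp$. For $d\ge3$, the set $\Phi$ cannot be split into two non-empty orthogonal parts. So no element lies in $U^\perp$, and the claim follows.

For $W$ spanned by elements of $\Phi$, let $A_W$ denote averaging over the corresponding subtorus. Then $A_WA_{n'}=A_{W+\R n'}$. If $W$ is proper and $n=n'+n''$ is as above, then $w_n\le2w_{n'}+2w_{n''}$, and \eqref{Harnack} yields
\[
A_W(w_nS)\le24\,A_{W+\R n'}(w_{n'}S)+24\,A_{W+\R n''}(w_{n''}S).
\]
Start from \eqref{Harnack}, where $W=\R n$, and apply this inequality $d-1$ times. Each resulting term is an average over the whole torus, hence a bounded multiple of Lebesgue measure.
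\end{proof}

\subsection{Admissible pair interactions}
Let $\JJ$ be the space of even real functions in $\ell^1(\frac12\Z^d)$. Fix $n\in\Phi\cup\{e_1,\dots,e_d\}$ and write $u=(t,y)$, where $t=u\cdot n/|n|$ and $y\in n^\perp$. We call $J\in\JJ$ \emph{$n$-admissible} if, for $t\ne0$, it is given by an absolutely convergent integral
\begin{equation}\label{adm}
J(t,y)=\int\e^{-E|t|+\ii\xi\cdot y}\,\gamma(\dd E,\dd\xi)
\end{equation}
with a positive measure $\gamma$ on $(0,\infty)\times n^\perp$. Such a $J$ is $\theta_n$-invariant.

The basic example, familiar from \cite{FILS}, is a power law:
\begin{equation}
K(u)=|u|^{-d-2}\quad(u\ne0),\qquad K(0)=0.
\end{equation}
It is admissible for every $n$, with $\gamma$ a positive multiple of $(E^2-|\xi|^2)_+\,\dd E\,\dd\xi$. Indeed, for real $|\zeta|<t$ the integral of $\e^{-Et+\xi\cdot\zeta}$ against this measure is Lorentz invariant and homogeneous of degree $-d-2$. It is therefore a multiple of $(t^2-|\zeta|^2)^{-(d+2)/2}$, and we continue analytically to $\zeta=\ii y$.

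\begin{lemma}\label{L:dense}
The functions $J\in\JJ$ such that $K+sJ$ is $n$-admissible for all small $|s|$ are dense among the $\theta_n$-invariant elements of $\JJ$.
\end{lemma}

\begin{proof}
These functions form a linear space. The set $\frac12\Z^d$ is contained in a product $t_0\Z\times Y$, where $Y$ is a lattice in $n^\perp$. So it suffices to approximate $1_{\{|t|=t_1\}}g(y)$, with $g$ real, even and finitely supported on $Y$. If $t_1=0$, this function already belongs to the space.

Let $t_1>0$. By Fourier inversion on $Y$, we have $g(y)=\int\tilde g(\xi)\e^{\ii\xi\cdot y}\dd\xi$ with $\tilde g$ real, bounded and supported in some ball $|\xi|\le R$. For bounded real $a$, define
\[
J(t,y)=1_{\{t\ne0\}}\,g(y)\int_{R+1}^{R+2}a(E)\,\e^{-E|t|}\,\dd E .
\]
This $J$ belongs to the space, because $E^2-|\xi|^2\ge1$ on the support of $a\tilde g$. It remains to see that the integrals over $E$ are dense in $\ell^1(\{t_0,2t_0,\dots\})$. If a bounded sequence $(b_j)$ annihilates all of them, then the power series $\sum_{j\ge1}b_j\e^{-Et_0j}$ vanishes on an interval. Hence $b=0$.
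\end{proof}

\section{Proof of stability}
We now construct Gibbs measures to which Sect.~\ref{S:spectral} applies. After rescaling $h$, we may assume $|f|\le1$. We use two vector-valued fields $(X_z)_{z\in\LL}$.
\begin{itemize}
\item[(E)] $X_z=f_b$ if $z$ is the midpoint of $b$, and $X_z=0$ at sites.
\item[(S)] In the gradient case, $X_x=\e^{2\pi\ii\phi_x/3}\in\mathbb C=\R^2$ at sites, and $X_z=0$ at midpoints.
\end{itemize}
The second is needed only for Theorem~\ref{T:well}. In both cases $X_z\cdot X_{z'}$ is a bounded continuous local function, which for gradient fields is unchanged when a constant is added to $\phi$. So each shift-invariant measure $\mu$ has a kernel $c(z,z')=\mu(X_z\cdot X_{z'})$.

\subsection{Reflection positivity on tori}
We regard configurations on $\T$ as periodic configurations on $\Z^d$. For $J\in\JJ$, consider the Hamiltonian
\begin{equation}\label{HJ}
\sum_{b\in\B}V_b-\sum_{z\in\LL/\Lambda}\ \sum_{z'\in\LL}J(z'-z)\,X_z\cdot X_{z'} .
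\end{equation}
Let $Z_\Lambda(V,J)$ be its partition function and define $P(V,J)$ as in \eqref{pressure}. The second term of \eqref{HJ} is at most $(d+1)\|J\|_1|\T|$ in absolute value. Thus $J\mapsto P(V,J)$ is convex and Lipschitz. It is also invariant under the symmetries of the cube.

A sequence of lattices $\Lambda_j\subset2^j\Z^d$ is \emph{optimal} for $J$ if $|\B|^{-1}\log Z_{\Lambda_j}(V,J)\to P(V,J)$. Let $G$ be any pointwise subsequential limit of the averaged correlations of the corresponding torus measures. Jensen's inequality gives
\begin{equation}\label{subgrad}
P(V,J+J')\ge P(V,J)+\tfrac1d\langle J',G\rangle,\qquad J'\in\JJ,
\end{equation}
where $\langle J',G\rangle=\sum_uJ'(u)G(u)$.

The next lemma shows that the tori can be adapted to a given direction at no cost in pressure.

\begin{lemma}\label{L:untwist}
If $J$ is $\theta_n$-invariant, there is an optimal sequence of lattices of the form
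\begin{equation}\label{adapted}
\Lambda=\Lambda_\perp\oplus\Z Ln,\qquad\Lambda_\perp\subset n^\perp .
\end{equation}
If $J$ is invariant under all $\theta_{e_i}$, there is an optimal sequence of rectangular lattices $\bigoplus_i\Z L_ie_i$.
\end{lemma}

\begin{proof}
Take $\Lambda\subset2^j\Z^d$ from an optimal sequence and define $N>0$ by $\{\lambda\cdot n\colon\lambda\in\Lambda\}=N\Z$. Let $\Lambda'$ be given by \eqref{adapted} with $\Lambda_\perp=\Lambda\cap n^\perp$ and $L=N/|n|^2$. Then $\Lambda'\subset2^{j-1}\Z^d$. Both tori consist of $N$ copies of the same layer, so they have equal volumes.

On both tori, delete the pair terms for which $z$ and $z'$ do not lie in a common slab $\{mN/2\le x\cdot n\le(m+1)N/2\}$. This changes \eqref{HJ} by at most
\[
C|\T|\sum_u|J(u)|\min\{1,(|u|+1)/N\}=o(|\T|).
\]
Let $Q(\zeta,\zeta')$ be the partition function of the slab with $m=0$, taken modulo $\Lambda_\perp$, given the configurations $\zeta,\zeta'$ on its two faces. Terms contained in a face are counted with weight one half. In the gradient case we pin a height in $\zeta$.

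By reflection symmetry, the slab with $m=-1$ has the same partition function. The modified partition functions for $\Lambda'$ and $\Lambda$ are therefore
\[
\int Q(\zeta,\zeta')^2\,\dd\zeta\,\dd\zeta'
\qquad\text{and}\qquad
\int Q(\zeta,\zeta')\,Q(\zeta,\sigma\zeta')\,\dd\zeta\,\dd\zeta',
\]
where $\sigma$ is a shift within the far face. Since $\sigma$ preserves the a priori measure, the second integral is at most the first, by the Cauchy--Schwarz inequality. So the lattices $\Lambda'$, reindexed, form an optimal sequence.

For the last claim, apply this construction with $n=e_1,\dots,e_d$ in turn. Each step preserves the direct summands obtained before.
\end{proof}

Recall that a measure is \emph{reflection positive} for $\theta$ if it is $\theta$-invariant and $F\cdot\theta F$ has non-negative expectation for every bounded real $F$ depending on one closed half of the system. On the torus \eqref{adapted}, the reflection $\theta_{n,m}$ fixes two planes pointwise, and these planes bound the two halves.

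\begin{lemma}\label{L:RP}
If $J$ is $n$-admissible, the measure defined by \eqref{HJ} on the torus \eqref{adapted} is reflection positive for every $\theta_{n,m}$.
\end{lemma}

\begin{proof}
We follow \cite{FILS}. Take $m=0$ and, in the gradient case, pin a height in the plane of reflection. Let $\ell=L|n|$. For points $z=(t,y)$ and $z'=(t',y')$ with $0<t,t'<\ell/2$, the coupling between $\theta_nz$ and $z'$ is
\[
M(z,z')=2\sum_{i\in\Z}\sum_{\lambda\in\Lambda_\perp}J(t+t'+i\ell,\ y'-y+\lambda).
\]
For fixed $i$, the sign of $t+t'+i\ell$ does not depend on $t,t'$. So the exponential in \eqref{adm} factorizes, and $J(t+t'+i\ell,y'-y)$ is positive semidefinite in $z,z'$. The absolutely convergent sum over $\Lambda_\perp$ preserves this property, as one sees by testing on periodic vectors cut off outside a large box. Thus $M$ is positive semidefinite.

The Boltzmann weight has the form
\[
W\cdot\theta_nW\cdot\exp\Bigl\{\sum_{z,z'}M(z,z')\,X_{\theta_nz}\cdot X_{z'}\Bigr\},
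\]
where $W$ depends on one closed half. Fix the variables on the two planes, diagonalize $M$ and expand the exponential. The integral of $F\cdot\theta_nF$ becomes a sum of squares.
\end{proof}

We also need the \emph{chessboard estimate} \cite{FILS,Biskup,BK}. Consider a rectangular torus with sides divisible by $2\ell$, and a measure that is reflection positive for all $\theta_{e_i,m}$. Let $F\ge0$ be bounded and depend on the configuration in $[0,\ell]^d$. Let $\Pi F$ be the product of the $|\T|/\ell^d$ images of $F$ under successive reflections in the faces of this box. Then
\begin{equation}\label{chess}
E(F)\le E(\Pi F)^{\ell^d/|\T|}.
\end{equation}
We write $P^F(V)$ for the quantity \eqref{pressure} with $\Pi F$ inserted in the partition function and the supremum restricted to rectangular lattices. Here $\ell$ is a power of two.

\subsection{Gibbs measures obeying the infrared bound}
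\begin{proposition}\label{P:state}
For every potential $V$ and either choice of $X$, there is a shift-invariant Gibbs measure $\mu$ with the following properties.
\begin{enumerate}
\item The spectral measure of $X$ under $\mu$ satisfies \eqref{IR}.
\item $\mu$ is reflection positive for all $\theta_{e_i,m}$.
\item If $F$ is as in \eqref{chess} and lower semicontinuous, then $\mu(F)\le\exp\{d\ell^d(P^F(V)-P(V))\}$.
\item $\mu(V_b)\le2(P(V/2)-P(V))$ for every edge $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\epsilon>0$ and take an optimal sequence of rectangular tori for $J=\epsilon K$. Average each torus measure over permutations of the coordinates. By Jensen's inequality, the expectation of $V_b$ is then at most
\[
\frac2{|\B|}\log\frac{Z_\Lambda(V/2,\epsilon K)}{Z_\Lambda(V,\epsilon K)}.
\]
This gives tightness. Let $\mu_\epsilon$ be a subsequential limit, and let $\mu$ be a subsequential limit of $\mu_\epsilon$ as $\epsilon\downarrow0$. Property (4) follows from the last display. Properties (2) and (3) follow from Lemma~\ref{L:RP} and \eqref{chess}, since the pair interaction changes all pressures by $O(\epsilon)$.

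In any fixed finite set, the conditional distributions of the torus measures differ from those prescribed by $V$ by $O(\epsilon)$ in total variation. The latter depend continuously on the boundary condition. Hence $\mu$ is a Gibbs measure for $V$.

It remains to prove (1). The averaged correlation $G_\epsilon$ of $\mu_\epsilon$ is invariant under all symmetries of the cube. It satisfies \eqref{subgrad} at $J=\epsilon K$, because $K$ and $P(V,\cdot)$ are invariant under permutations of the coordinates.

Fix $n\in\Phi$ and let $\mathcal C_n$ be the set of averaged correlations of $n$-positive kernels. This is a convex, weak-$*$ compact set of even, $\theta_n$-invariant elements of $\ell^\infty(\frac12\Z^d)$. We claim that $G_\epsilon\in\mathcal C_n$.

Let $J$ be as in Lemma~\ref{L:dense}, and choose $s>0$ so that $\epsilon K+sJ$ is $n$-admissible. Take an optimal sequence of the form \eqref{adapted} for $\epsilon K+sJ$, and let $G'$ be a limit of its averaged correlations. Then $G'\in\mathcal C_n$ by Lemma~\ref{L:RP}. Applying \eqref{subgrad} at both interactions, we get
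\[
\tfrac sd\langle J,G_\epsilon\rangle\le P(V,\epsilon K+sJ)-P(V,\epsilon K)\le\tfrac sd\langle J,G'\rangle .
\]
Thus $\langle J,G_\epsilon\rangle\le\sup_{G\in\mathcal C_n}\langle J,G\rangle$. By Lemma~\ref{L:dense}, this extends to all $\theta_n$-invariant $J\in\JJ$. By symmetrization it extends to all $J\in\ell^1$. The Hahn--Banach theorem proves the claim.

Lemma~\ref{L:one} now shows that the spectral measure of $\mu_\epsilon$ satisfies \eqref{Harnack} for every $n\in\Phi$. So it satisfies \eqref{IR}, and that bound passes to the limit $\epsilon\downarrow0$.
\end{proof}

\begin{remark}\label{R:tilt}
Suppose that a shift-invariant gradient measure has property (2) and integrable $\eta_b$. Then the spatial average $u_i$ of the gradients in direction $i$ vanishes almost surely. Indeed, $u_i$ can be computed in a half-space and changes sign under $\theta_{e_i}$. Reflection positivity applied to $\tanh u_i$ gives $-E(\tanh^2u_i)\ge0$.
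\end{remark}

We record how \eqref{IR} controls spatial averages. For even $\ell$, let $g_\ell(k)$ be the average of $\e^{\ii k\cdot x}$ over the sites of $[0,\ell)^d$. Then $|g_\ell|\le1$, $g_\ell(\boldsymbol\pi)=0$ and $\int|g_\ell|^2\dd k=(2\pi/\ell)^d$. Splitting the integral at distance $1/\ell$ from $\{0,\boldsymbol\pi\}$, we obtain
\begin{equation}\label{rate}
\int_{k\ne0}|g_\ell|^2\,\dd S\le C_d\int\frac{|g_\ell|^2}{w}\,\dd k\le C\ell^{2-d},
\end{equation}
where $C$ depends only on $d$. The same bound holds for $g_\ell(\cdot-\boldsymbol\pi)$, with the point $\boldsymbol\pi$ removed in place of $0$.

Let $\bar f_\ell$ be the average of $f_{\langle x,x+e_i\rangle}$ over $x\in[0,\ell)^d$ and $i=1,\dots,d$.

\begin{lemma}\label{L:conc}
Suppose that $p_V$ is differentiable at $0$, with gradient $v$. Let $\mu$ be the measure of Proposition~\ref{P:state} for the field {\rm(E)}. Then, for even $\ell$ and with $C$ depending only on $d$,
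\begin{equation}\label{conc}
\mu\bigl(|\bar f_\ell-v|^2\bigr)\le C\ell^{2-d}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar f=\lim\bar f_\ell$, which exists by the ergodic theorem. By \eqref{rate}, applied to each of the $d$ directions of edges, the bound holds with $\bar f$ in place of $v$. So we need to show that $\bar f=v$ almost surely.

Let $F=\exp\{h\cdot\sum_bf_b/m_b\}$. Here the sum runs over the edges in $[0,\ell]^d$, and $m_b$ is the number of translates of this box by $\ell\Z^d$ that contain $b$. Then $\Pi F=\exp\{h\cdot\sum_{b\in\B}f_b\}$, so $P^F(V)\le p_V(h)$. Property (3) and Markov's inequality show, as $\ell\to\infty$, that
\[
h\cdot\bar f\le p_V(h)-p_V(0)\qquad\text{almost surely}.
\]
Using this for all rational $h$, we get $\bar f\in\partial p_V(0)=\{v\}$.
\end{proof}

\subsection{Phase diagrams}\label{S:proofs}
\begin{proof}[Proof of Theorem~\ref{T:limit}]
Since $p_{V_n}\to p_V$ pointwise, we have $v\in\partial p_V(0)$. Let $\mu_n$ be the measure of Lemma~\ref{L:conc} for $V_n$. In the gradient case, property (4) bounds $\mu_n(|\eta_b|)$ uniformly. So in both cases a subsequence converges to a shift-invariant measure $\mu$. The finite-volume conditional distributions for $V_n$ converge to those for $V$, locally uniformly in the boundary condition. Hence $\mu$ is a Gibbs measure for $V$.

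The bound \eqref{conc} passes to the limit, so $\bar f=v$ holds $\mu$-almost surely. Property (2) passes to the limit as well, so Remark~\ref{R:tilt} applies in the gradient case. The ergodic components of a shift-invariant Gibbs measure are Gibbs measures \cite{Georgii,Sheffield}. Almost every component of $\mu$ is therefore a phase with density $v$.
\end{proof}

We use two facts from convex analysis. First, let $E_{V'}(h)$ be the set of limits of $\nabla p_{V'}(h_j)$ along sequences $h_j\to h$ of points of differentiability. This set-valued map is bounded and has a closed graph. By \cite[Theorem~25.6]{Rock} and Theorem~\ref{T:limit},
\begin{equation}\label{E}
\partial p_{V'}(h)=\operatorname{conv}E_{V'}(h),\qquad E_{V'}(h)\subset\DD(V'-h\cdot f).
\end{equation}
Second, given $v\in\partial p_V(0)$, let $h_v(V')$ be the minimizer of $p_{V'}(h)-v\cdot h+|h|^2$. For $V'=V$ the minimizer is $0$. Since pointwise convergence of convex functions is locally uniform,
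\begin{equation}\label{prox}
v-2h_v(V')\in\partial p_{V'}\bigl(h_v(V')\bigr),\qquad h_v(V')\to0\ \text{ as }V'\to V.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:stable}]
Choose $v\in\partial p_V(0)\setminus\DD(V)$ and set $h(V')=h_v(V')$. If the claim fails, there are $V_n\to V$ such that the diameter of $\partial p_{V_n}(h(V_n))$ tends to zero. By \eqref{E} and \eqref{prox}, there are then points $h_n\to0$ with $\nabla p_{V_n}(h_n)\to v$. Theorem~\ref{T:limit}, applied to $V_n-h_n\cdot f$, gives $v\in\DD(V)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rule}]
Take $\epsilon$ so small that each $B_i$ is disjoint from the convex hull of the other balls. By Theorem~\ref{T:limit}, there is $\delta>0$ such that $E_{V'}(h)\subset\bigcup_iB_i$ for $|h|\le\delta$ and all $V'$ close to $V$. For these $h$ and $V'$, \eqref{E} shows that the following conditions are equivalent:
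\begin{equation}\label{equiv}
E_{V'}(h)\cap B_i\ne\emptyset,\qquad\DD(V'-h\cdot f)\cap B_i\ne\emptyset,\qquad\partial p_{V'}(h)\cap B_i\ne\emptyset .
\end{equation}
By \eqref{prox}, they hold at $h=h_{v_i}(V')$ once $V'$ is close enough to $V$. We may therefore define
\[
p_i(h)=\max\bigl\{p_{V'}(g)+u\cdot(h-g)\colon|g|\le\delta,\ u\in E_{V'}(g)\cap B_i\bigr\}.
\]
This is a maximum over a non-empty compact set. The function $p_i$ is convex, its subgradients lie in $B_i$, and $p_i\le p_{V'}$.

Let $|h|\le\delta$. If \eqref{equiv} holds, then the choice $g=h$ gives $p_i(h)=p_{V'}(h)$. Conversely, if this equality holds, then a maximizing $u$ belongs to $\partial p_{V'}(h)\cap B_i$. This proves (1) and (2).

Let $\pi$ be the orthogonal projection onto the complement of the span of the vectors $v_i-v_0$, and identify that complement with $\R^{r-k}$. Set
\[
\Psi(h)=\bigl(p_1(h)-p_0(h),\dots,p_k(h)-p_0(h),\pi h\bigr).
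\]
This differs from an invertible linear map, depending only on the $v_i$, by a map with Lipschitz constant at most $2\epsilon\sqrt k$. For small $\epsilon$ it is thus a bi-Lipschitz homeomorphism, with constants independent of $V'$. Finally, $p_i$ agrees with $p_{V'}$ at $h_{v_i}(V')$, which tends to zero. Hence $\Psi(0)\to0$, and (3) follows.
\end{proof}

\section{Two gradient models}
\subsection{The end of the order-disorder transition}\label{S:critical}
Let $O\subset\B$ be the set of ordered edges. We now write $\kappa_b=q$ for $b\in O$ and $\kappa_b=1$ otherwise. Integrating out the heights and using the matrix-tree theorem, we find, as in \cite{Buchholz}, that $O$ has weight proportional to
\begin{equation}\label{weight}
\e^{h|O|}\,\TT(\kappa)^{-1/2},\qquad\TT(\kappa)=\sum_{t\text{ spanning tree of }\T}\ \prod_{b\in t}\kappa_b .
\end{equation}

For this model the normalized logarithm of the partition function converges along every sequence $\Lambda_j\subset2^j\Z^d$. To see this, fix a power of two $\ell$ and consider the connected grid of sites having some coordinate divisible by $\ell$. Let $\TT_\ell$ be the product of the determinants of the weighted Dirichlet Laplacians in the cubes complementary to the grid. Completing wired spanning forests by a fixed spanning tree of the grid gives $\TT\ge\TT_\ell$. Fischer's determinant inequality gives $\TT\le(2dq)^{d|\T|/\ell}\TT_\ell$. With $\TT_\ell$ in place of $\TT$, the sum over $O$ factorizes over the cubes. Letting $\ell\to\infty$ proves the convergence.

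The next lemma is a Dobrushin-type estimate; compare the uniqueness results for $d\ge4$ in \cite{Buchholz}.

\begin{lemma}\label{L:nojump}
If $\alpha:=q^3(q-1)^2\e^{-|h|}<1$, then $p_q$ is differentiable at $h$.
\end{lemma}

\begin{proof}
For conductances $\kappa\in[1,q]^\B$, let $Y_\kappa=\nabla(\nabla^*\kappa\nabla)^{-1}\nabla^*$. Since $\kappa^{1/2}Y_\kappa\kappa^{1/2}$ is an orthogonal projection, $\|Y_\kappa\|\le1$. Let $\kappa^b$ be $\kappa$ with $\kappa_b$ reset to one, and put $R_b=Y_{\kappa^b}(b,b)\in[0,1]$. Given the other marks, $b$ is ordered with probability
\begin{equation}\label{pi}
\pi_b^h(\kappa)=\frac{\e^h}{\e^h+\sqrt{1+(q-1)R_b}}.
\end{equation}
The derivative of this expression in $R_b$ is at most $(q-1)\sqrt q\,\e^{-|h|}$ in absolute value. For $b'\ne b$, the rank-one perturbation formula gives
\[
\Bigl|\frac{\partial R_b}{\partial\kappa_{b'}}\Bigr|=Y_{\kappa^b}(b,b')^2\le q^2\,Y_\kappa(b,b')^2,
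\]
and the sum of the right-hand side over $b$ is at most $q^2$. Changing one conductance at a time, we obtain
\[
\sum_b|\pi_b^h(\kappa)-\pi^{h'}_b(\kappa')|\le\alpha\,|O\triangle O'|+|\B|\,|h-h'| .
\]

Couple the heat-bath dynamics at $h$ and $h'$ by updating the same edge with an optimal coupling. A stationary law of the pair couples the two torus measures. Under it, $E|O\triangle O'|$ equals the expectation of the left-hand side above. So the two densities differ by at most $|h-h'|/(1-\alpha)$, on every torus. In the limit,
\[
p_q(h+s)+p_q(h-s)-2p_q(h)\le s^2/(1-\alpha),
\]
which proves the claim.
\end{proof}

For large $q$ we recover the transition of \cite{BK}, now for $d\ge3$.

\begin{lemma}\label{L:jump}
If $q$ is sufficiently large, then $\Delta(q)>0$.
\end{lemma}

\begin{proof}
Consider a rectangular torus with shortest side $L$. Call a site \emph{mixed} if it touches both ordered and disordered edges, and let $N$ be the number of mixed sites. Let $k$ be the number of components of the graph $(\T,O)$, and $k_0$ the number of its isolated sites. Then
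\[
|\T|-\frac{|O|}d=k_0+M,\qquad M=\sum_{x\text{ mixed}}\Bigl(1-\frac{\deg_Ox}{2d}\Bigr)\ge\frac N{2d}.
\]
A component with at least two and fewer than $L$ sites meets at least $2d-1$ coordinate lines. Each of these lines leaves it through at least two disordered edges. Such a component therefore contributes at least $(4d-2)/(2d)\ge3/2$ to $M$. Hence
\[
k\le k_0+\frac23M+\frac{|\T|}L\le|\T|-\frac{|O|}d-\frac N{6d}+\frac{|\T|}L .
\]
Also, $q^{|\T|-k}\le\TT(\kappa)\le2^{|\B|}q^{|\T|-k}$. So the weight \eqref{weight} is at most
\[
\bigl(\e^hq^{-1/(2d)}\bigr)^{|O|}\,q^{-N/(12d)+|\T|/(2L)}.
\]
The first factor is at most $2^{|\B|}$ times the larger of the weights of $O=\emptyset$ and $O=\B$. It follows that $E(q^{N/(12d)})\le\e^{C|\T|}$ for large $L$, with $C$ depending only on $d$. This bound, with a larger $C$, persists when the interaction $\epsilon K$, $\epsilon\le1$, is added. By Jensen's inequality, the measure $\mu$ constructed in Proposition~\ref{P:state} satisfies
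\begin{equation}\label{mixed}
\mu(0\text{ is mixed})\le C/\log q,
\end{equation}
uniformly in $h$.

Suppose that $\Delta(q)=0$. By \eqref{pi}, the continuous function $p_q'$ tends to $0$ and $1$ as $h\to-\infty$ and $h\to+\infty$. So $p_q'(h)=1/2$ for some $h$. By Lemma~\ref{L:conc}, there is $\ell=\ell(d)$ such that $\mu(|\bar f_\ell-\frac12|^2)\le\frac18$ at this $h$. But $\bar f_\ell\in\{0,1\}$ unless the box contains a mixed site. For large $q$ this contradicts \eqref{mixed}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:critical}]
Lemmas \ref{L:nojump} and \ref{L:jump} give the first assertions, including $1<q_\star<\infty$. The potential depends continuously on $(q,h)$.

Suppose that $\Delta(q_\star)>0$, and let $h_\star$ be a point of non-differentiability. If some point of $\partial p_{q_\star}(h_\star)$ were not the density of a phase, Theorem~\ref{T:stable} would give $\Delta(q)>0$ for $q$ slightly below $q_\star$. This is impossible, so (b) holds.

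Suppose now that $\Delta(q_\star)=0$. By Lemma~\ref{L:nojump}, all transitions with $q\le q_\star+1$ occur in a bounded range of $h$. Limits of subgradients of $p_q$, as $q\to q_\star$, are subgradients of $p_{q_\star}$. Hence $\Delta(q)\to0$. By the definition of $q_\star$, there are transition points $(q_n,h_n)$ with $q_n\downarrow q_\star$, and we may assume $h_n\to h_\star$. By \eqref{E}, both endpoints of $\partial p_{q_n}(h_n)$ are densities of phases. Both converge to $p'_{q_\star}(h_\star)$, so (a) holds.
\end{proof}

\subsection{The double-well potential}\label{S:well}
Call $\sigma$ a \emph{height function} if $|\sigma_x-\sigma_y|=1$ on every edge and $\sigma_0=0$. On $\Z^d$, or on a box containing the origin, reduction modulo $3$ identifies height functions with the proper $3$-colorings that give the origin color $0$. Let $s$ be the topological entropy of proper $3$-colorings of $\Z^d$. By subadditivity, a box $Q$ has at least $\e^{s|Q|}$ proper colorings.

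We use the following result of Peled and Spinka \cite[Theorems~1.1--1.3]{PeSp}. For $d\ge d_0$, every periodic measure of maximal entropy on proper $3$-colorings is a mixture of six extremal Gibbs measures. These are invariant under even translations and are indexed by a color and a parity. In each of them, a site of the given parity has the given color with probability at least $9/10$, and the law is symmetric in the other two colors.

Let $\mu_\beta$ be the measure of Proposition~\ref{P:state} for the potential \eqref{DW} and the field (S).

\begin{lemma}\label{L:ice}
The measures $\mu_\beta$ are tight as $\beta\to\infty$, and every limit $\nu$ is carried by height functions. Reducing modulo $3$ and adding an independent uniform color turns $\nu$ into a shift-invariant measure of maximal entropy.
\end{lemma}

\begin{proof}
For $\beta\ge1$ we have $P(V/2)\le C$. Restricting each $\phi_x$ to within $\beta^{-1/2}$ of the parity of $x$ gives $P(V)\ge-C-C\log\beta$. By property (4),
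\[
\mu_\beta\bigl((\eta_b^2-1)^2\bigr)\le C(1+\log\beta)/\beta .
\]
This proves the first sentence.

Fix a height function $\sigma$ on $[0,\ell]^d$, with $\ell$ a power of two, and fix $\delta\in(0,1)$. Let $F$ be the indicator that $|\nabla_b(\phi-\sigma)|<\delta$ on all edges of the box. Then $\Pi F$ imposes the same condition on the whole torus, with $\sigma$ extended by reflections. For any height function $\sigma$ on $\T$ and $\psi=\phi-\sigma$, the condition $|\nabla_b\psi|<\delta$ implies
\[
\beta(2-\delta)^2(\nabla_b\psi)^2\le V_b\le\beta(2+\delta)^2(\nabla_b\psi)^2 .
\]
Let $Z_{\rm G}$ be the torus partition function for the potential $\eta^2$. The partition function with $\Pi F$ inserted is then at most $Z_{\rm G}\,(\sqrt\beta(2-\delta))^{1-|\T|}$.

Let $\mathcal N$ be the number of height functions on $\T$. Distinct height functions give disjoint sets of configurations $\phi$, and so
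\[
Z_\Lambda(V)\ge\mathcal N\,Z_{\rm G}\,\bigl(\sqrt\beta(2+\delta)\bigr)^{1-|\T|}\,a_\beta^{|\B|},
\]
where $a_\beta\to1$ as $\beta\to\infty$. The last factor comes from \v Sid\'ak's inequality \cite{Sidak}: for a centered Gaussian field, the probability that all $|\nabla_b\psi|<\delta$ is at least the product of the individual probabilities. Here each variance is at most $1/\beta$.

Next, $\mathcal N\ge\e^{(s-o(1))|\T|}$ on rectangular tori. Indeed, the torus consists of $2^d$ reflected copies of a box $Q$. Height functions on $Q$ have at most $2^{|\partial Q|}$ boundary values. One of these has at least $\frac13\e^{s|Q|}2^{-|\partial Q|}$ extensions, which can be chosen independently in the $2^d$ copies.

Now apply property (3), and let $\beta\to\infty$ and then $\delta\downarrow0$. We find that $\nu$ gives each height function on $[0,\ell]^d$ probability at most $\e^{-s\ell^d}$. So the associated measure on colorings has specific entropy at least $s$.
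\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:well}]
Give $\phi_0$ an independent uniform value in $[0,3)$, so that $X_x=\e^{2\pi\ii\phi_x/3}$ is stationary. For even $\ell$, let $X^{\rm e}_\ell$ and $X^{\rm o}_\ell$ be the averages of $X$ over the even and the odd sites of $[0,\ell)^d$. Then
\[
M_\ell=|X_\ell^{\rm e}|-|X_\ell^{\rm o}|
\]
is a bounded continuous local function of the gradients. By \eqref{rate} and its version at $\boldsymbol\pi$, it converges in $L^2(\mu_\beta)$ to a limit $M$, and
\begin{equation}\label{M}
\mu_\beta\bigl(|M_\ell-M|\bigr)\le C\ell^{1-d/2}
\end{equation}
uniformly in $\beta$. The variable $M$ is invariant under even translations and changes sign under odd ones.

In each of the six measures of Peled and Spinka, the average of $X$ over the distinguished sublattice converges to a number of modulus at least $17/20$. On the other sublattice the distinguished color has probability $a\le1/10$, so the limit has modulus $(1-3a)/2\le1/2$. By Lemma~\ref{L:ice}, every limit $\nu$ of $\mu_\beta$ therefore satisfies $\liminf_\ell\nu(|M_\ell|)\ge1/3$. Together with \eqref{M}, this gives
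\[
\liminf_{\beta\to\infty}\mu_\beta(|M|)\ge1/3 .
\]

For large $\beta$, the event $\{M>0\}$ thus has positive probability. It is invariant under even translations, so it agrees almost surely with a tail event, and $\mu_\beta(\,\cdot\mid M>0)$ is a Gibbs measure. This measure has zero tilt by Remark~\ref{R:tilt}. Its unit shifts are carried by $\{M<0\}$.
\end{proof}

\end{document}
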